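\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{tikz}

\newtheorem{mytheorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}

\def\RR{\mathbb R}
\def\e{\varepsilon}
\def\HH{\mathcal H}
\def\Si{\Sigma}
\def\In{\mathrm{in}}
\def\Out{\mathrm{out}}

\title{Sparkling saddle loops and the number of limit cycles on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on a closed surface with two handles the number of limit cycles need not be bounded in a typical compact family of vector fields. We describe a graph of ten connections between six hyperbolic saddles that generates arbitrarily many hyperbolic limit cycles in every unfolding which splits the connections independently. Such graphs persist in ten-parameter families. Therefore the analogue of the Hilbert--Arnold problem has a negative answer on an open set of families, even when all singular points are hyperbolic. It also follows that on a compact algebraic surface of genus at least two, polynomial vector fields of bounded degree can have arbitrarily many limit cycles. The cycles are produced by two cascades of sparkling saddle loops, one contracting and one expanding.
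\end{abstract}

\section{Introduction}

Let a vector field $v$ on a closed surface $M$ have several hyperbolic saddles, and let some of their separatrices connect them into a graph $\Gamma$. When the connections are broken, limit cycles may appear near $\Gamma$. If $M$ is the sphere, such a cycle runs along each connection at most once, because a closed trajectory cannot cross a transversal segment twice. On a handle there is no such restriction. I.~Shilin~\cite{Sh} showed that breaking a single saddle loop on a handle can create longer loops of the same saddle, which he called \emph{sparkling saddle loops}. Each of them gives rise to still longer ones, and together they fill out the Cantor set of parameters studied by C.~Boyd~\cite{B} for Cherry flows. A trajectory that accompanies a loop of a late generation passes by the saddle at many different scales. We will see that these passages can do the work of many different saddles.

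We need some terminology to describe our graph. On an oriented surface, a trajectory that approaches a saddle slightly to the left of a stable separatrix $\gamma$ leaves along a definite unstable separatrix $\gamma'$ and stays to the left of it. We then say that $\gamma$ \emph{turns left into} $\gamma'$. It turns right into the other unstable separatrix, and for the second stable separatrix left and right are interchanged. The \emph{characteristic number} of a saddle is the modulus of its negative eigenvalue divided by the positive one. The saddle is \emph{dissipative} if this number exceeds~1.

\begin{defin}\label{def:block}
A \emph{block} consists of three dissipative saddles $P,Q,E$ and four connections
$$\gamma_0\colon Q\to P,\qquad \gamma_1\colon P\to Q,\qquad \gamma_2\colon P\to E,\qquad \gamma_3\colon E\to Q$$
such that $\gamma_0$ turns left into $\gamma_2$, $\gamma_2$ turns left into $\gamma_3$, and $\gamma_1$ turns left into $\gamma_0$. The remaining stable separatrix $\gamma_\In$ of $P$ is the \emph{entrance} of the block. The remaining unstable separatrix $\gamma_\Out$ of $E$ is its \emph{exit}.

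A smooth vector field $v$ on $M$ belongs to the class $\HH(M)$ if some oriented open subset of $M$ contains
\begin{enumerate}
\item a block of the field $v$;
\item a block of the field $-v$, taken with respect to the opposite orientation and disjoint from the first one;
\item a trajectory that is the entrance of both blocks and a trajectory that is the exit of both blocks.
\end{enumerate}
The resulting graph of six saddles and ten connections is denoted by $\Gamma$, see Fig.~\ref{fig:graph}.
\end{defin}

\begin{figure}[h]
\centering
\begin{tikzpicture}[>=stealth]
\node[circle,draw] (P) at (0,0) {$P$};
\node[circle,draw] (Q) at (-2.8,1.3) {$Q$};
\node[circle,draw] (E) at (0,2.6) {$E$};
\node[circle,draw] (Ph) at (3.6,0) {$\hat P$};
\node[circle,draw] (Qh) at (6.4,1.3) {$\hat Q$};
\node[circle,draw] (Eh) at (3.6,2.6) {$\hat E$};
\draw[->] (Q) to[bend left=14] node[above] {$\gamma_0$} (P);
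\draw[->] (P) to[bend left=14] node[below] {$\gamma_1$} (Q);
\draw[->] (P) -- node[right] {$\gamma_2$} (E);
\draw[->] (E) -- node[above] {$\gamma_3$} (Q);
\draw[<-] (Qh) to[bend right=14] node[above] {$\hat\gamma_0$} (Ph);
\draw[<-] (Ph) to[bend right=14] node[below] {$\hat\gamma_1$} (Qh);
\draw[<-] (Ph) -- node[left] {$\hat\gamma_2$} (Eh);
\draw[<-] (Eh) -- node[above] {$\hat\gamma_3$} (Qh);
\draw[->] (E) -- node[above] {$\gamma_\Out$} (Eh);
\draw[->] (Ph) -- node[below] {$\gamma_\In$} (P);
\end{tikzpicture}
\caption{$\Gamma$ as an abstract directed graph. Hats mark the second block. On the surface, each block occupies a handle.}\label{fig:graph}
\end{figure}

The existential part of Hilbert's 16th problem asks whether the number of limit cycles of a planar polynomial vector field is bounded in terms of its degree. Its analytic counterpart is the finite cyclicity conjecture of R.~Roussarie~\cite{R}. Its smooth counterpart is the Hilbert--Arnold problem: is the number of limit cycles uniformly bounded in a generic family of vector fields on the sphere with a compact finite-dimensional base? See~\cite{I} for a survey. Yu.~Ilyashenko and S.~Yakovenko~\cite{IY} proved that the answer is positive for families whose singular points are elementary, in particular hyperbolic. V.~Kaloshin~\cite{K} bounded the number of cycles born from an elementary polycycle in a generic family by an explicit function of the number of parameters.

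In the other direction, a polycycle with $n$ saddles can generate $n$ cycles if its connections are broken one after another and its stability changes at each step~\cite{Re,HWB}. In this construction every new cycle uses up a saddle and a parameter. It turns out that on a surface with two handles six saddles and ten parameters suffice for any number of cycles.

\begin{mytheorem}\label{thm:open}
Let $M$ be a closed connected surface that is either orientable of genus at least $2$ or non-orientable of genus at least $5$, and let $k\ge 10$. The space of smooth $k$-parameter families of vector fields on $M$, with a closed ball as the base, contains a non-empty open set with the following properties. In every family from this set all singular points are hyperbolic, and for every $N$ some field of the family has at least $N$ hyperbolic limit cycles.
\end{mytheorem}

A single smooth family with unboundedly many cycles is easy to build on any surface by means of flat functions. The point of Theorem~\ref{thm:open} is that the property holds for \emph{every} family in an open set. Hence no genericity assumption removes it, and it passes to analytic and algebraic families.

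\begin{cor}
Let $M=\{F=0\}\subset\RR^3$ be a compact connected surface of genus at least $2$, where $F$ is a polynomial and $\nabla F\ne0$ on $M$. Then there is a number $d$ such that for every $N$ some polynomial vector field of degree at most $d$ is tangent to $M$ and has at least $N$ hyperbolic limit cycles on $M$.
\end{cor}

For example, one can take $F=(x^2-x^4-y^2)^2+z^2-1/100$. We deduce Theorem~\ref{thm:open} from the following local statement. Call an unfolding of a field $v\in\HH(M)$ \emph{generic} if it splits the ten connections independently; the precise definition is in Section~\ref{sec:prelim}.

\begin{mytheorem}\label{thm:local}
Let $\{v_\e\}$ be a generic smooth unfolding of a field $v=v_0\in\HH(M)$. Then for every $N$ and every neighborhood of $\Gamma$ there are arbitrarily small $\e$ such that $v_\e$ has at least $N$ hyperbolic limit cycles in this neighborhood.
\end{mytheorem}

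No conditions on the characteristic numbers are needed beyond the inequalities in Definition~\ref{def:block}.

To prove Theorem~\ref{thm:local}, we choose the parameters so that $P$ has a sparkling loop of a late generation, and we follow the trajectories that come in through the entrance. They accompany the loop and then leave through the exit. In logarithmic coordinates their transition map is close to a concave broken line. This line has one corner for each generation, and the corners can be placed as far apart as we like. The second block gives another such line in reversed time. Closed trajectories correspond to intersections of the two lines, and we obtain many intersections by interlacing the corners.

The return map of a block is a contracting map with two monotone branches. The combinatorics of such maps is classical~\cite{GGT}, and linear recursions for the logarithms of their successive scales are familiar from circle maps with a flat interval~\cite{GJ}. We derive what we need of both directly. The alternation of stability that produces the cycles is the idea of~\cite{Re,HWB}, with generations of loops in place of distinct saddles.

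The construction needs two disjoint handles. It says nothing about the sphere, and we do not know whether Theorem~\ref{thm:open} holds on the torus.

\section{Unfoldings of separatrix graphs}\label{sec:prelim}

Throughout the paper smooth means $C^\infty$. A \emph{family} $\{v_\e\}$ is a vector field on $M$ that depends smoothly on a parameter $\e\in\RR^k$. Families with a given compact base are endowed with the $C^\infty$ topology. An \emph{unfolding} of $v$ is a family defined near $\e=0$ with $v_0=v$.

Let $v\in\HH(M)$. Draw short disjoint transversals $\Si_0,\dots,\Si_3$, $\hat\Si_0,\dots,\hat\Si_3$, $\Si_\In$, $\Si_\Out$ to the ten connections. Give each of them a coordinate that increases to the left. Note that the left side for $v$ coincides with the left side for $-v$ taken with the opposite orientation.

In an unfolding, each connection is replaced by a stable and an unstable separatrix. They cross the transversal at two points that depend smoothly on $\e$, and the difference of the coordinates of these points is called the \emph{splitting}. The unfolding is \emph{generic} if the ten splittings have linearly independent differentials at $\e=0$. In this case we restrict $\e$ to a suitable ten-dimensional subspace and use the splittings as coordinates on it.

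We use the following standard description of the passage by a saddle.

\begin{thm}[{\cite{Mo}, see also \cite[Chapter 5]{R}}]\label{thm:dulac}
Consider a hyperbolic saddle in a smooth family, with characteristic number $\lambda(\e)$, and one of its four sectors. Let $\Delta(x,\e)$ be the transition map through this sector between two transversals, where both the argument and the value are the distances from the respective separatrices. Then for small $x>0$ and small $\e$
$$\Delta(x,\e)=x^{\lambda(\e)}\bigl(c(\e)+\phi(x,\e)\bigr),$$
where $c$ is continuous and positive, and $\phi$ and $x\,\partial_x\phi$ tend to zero as $x\to0$ uniformly in~$\e$.
\end{thm}

These maps are called \emph{Dulac maps}. We will omit $\e$ from their notation.

On $\Si_0,\dots,\Si_3$ and $\Si_\In$ we move the origin to the stable separatrix. The splittings $\sigma_0,\dots,\sigma_3,\sigma_\In$ are then the coordinates of the unstable separatrices. Let $x_\Out$ be the coordinate of the separatrix of $E$ on $\Si_\Out$. By the rules for turns, the first block has the following seven transitions, where $x>0$:
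\begin{equation}\label{eq:trans}
\begin{aligned}
\Si_0\to\Si_1&\colon\ -x\mapsto\sigma_1-\Delta_{01}(x), &\qquad \Si_1\to\Si_0&\colon\ x\mapsto\sigma_0+\Delta_{10}(x),\\
\Si_0\to\Si_2&\colon\ x\mapsto\sigma_2+\Delta_{02}(x), & \Si_2\to\Si_3&\colon\ x\mapsto\sigma_3+\Delta_{23}(x),\\
\Si_\In\to\Si_1&\colon\ x\mapsto\sigma_1+\Delta_{\In}(x), & \Si_3\to\Si_0&\colon\ -x\mapsto\sigma_0-\Delta_{30}(x),\\
&& \Si_2\to\Si_\Out&\colon\ -x\mapsto x_\Out-\Delta_{\Out}(x).
\end{aligned}
\end{equation}
The maps $\Delta_{01},\Delta_{02},\Delta_\In$ are Dulac maps of $P$, the maps $\Delta_{10},\Delta_{30}$ belong to $Q$, and $\Delta_{23},\Delta_\Out$ belong to $E$. Denote the characteristic numbers of $P,Q,E$ at $\e=0$ by $\nu,\mu,\kappa$, and put $q=\nu\kappa$. All four numbers exceed~1.

We apply the same conventions to the second block and the field $-v_\e$, and mark its objects with hats. We put $\sigma_\Out=x_\Out-\hat x_\Out$. We will always take $\sigma_\In=0$, so that both blocks use the same coordinate on $\Si_\In$.

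\section{Proof of Theorem~\ref{thm:open}}

In this section we take Theorem~\ref{thm:local} for granted.

\subsection{A field of class $\HH(M)$}

Take six oriented discs with linear saddles, three of them dissipative for the given direction of time and three for the reversed one. Join them by ten flow boxes as prescribed in Definition~\ref{def:block}, respecting the orientations. This gives a vector field on an oriented surface $S$ with boundary that retracts onto $\Gamma$.

Let us find the topological type of $S$. A block is a theta graph with vertices $P,Q$ and edges $\gamma_0$, $\gamma_1$, $\gamma_2\cup E\cup\gamma_3$. By the rules for turns, the edges have this counterclockwise order at both vertices. Hence a neighborhood of a block has connected boundary and Euler characteristic $-1$, that is, it is a torus with a hole. The band along $\gamma_\In$ joins two such tori into a surface of genus 2 with one hole. The band along $\gamma_\Out$ respects the orientation, so it divides this hole in two. Thus $S$ is a surface of genus 2 with two holes, and it embeds in every surface $M$ allowed in Theorem~\ref{thm:open}.

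Extend the field from a neighborhood of $\Gamma$ to $M$. After a perturbation away from $\Gamma$, all its singular points are hyperbolic. Denote the result by $v$.

\subsection{The open set of families}

On each connection choose a small flow box that meets no other connection. In rectifying coordinates with $v=\partial/\partial x_1$, put $w_j=\chi\,\partial/\partial x_2$, where $\chi\ge0$ is a bump function that is positive somewhere on the $j$-th connection. In the family
\begin{equation}\label{eq:family}
v_\e=v+\e_1w_1+\dots+\e_{10}w_{10}
\end{equation}
the Jacobian matrix of the splittings at $\e=0$ is diagonal and invertible. Add dummy parameters if $k>10$. Take as the base a ball so small that all singular points remain hyperbolic and the splittings are defined on it.

Consider a family close to~\eqref{eq:family}. Its singular points are hyperbolic, and its splittings are $C^1$-close to those of~\eqref{eq:family}. Hence they vanish simultaneously at some interior point of the base and have independent differentials there. The inequalities on the characteristic numbers persist. So the perturbed family contains a field of class $\HH(M)$ and unfolds it generically. Theorem~\ref{thm:local} applies, and Theorem~\ref{thm:open} follows.

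\subsection{Polynomial vector fields}

Let $M=\{F=0\}$ be as in the Corollary. Every smooth field $w$ tangent to $M$ can be written as $\nabla F\times u$ with $u=(w\times\nabla F)/|\nabla F|^2$. Extend $u$ smoothly to $\RR^3$ and approximate it, together with any finite number of derivatives, by a polynomial field $\tilde u$. Then $\nabla F\times\tilde u$ is polynomial, tangent to $M$, and close to $w$ on $M$.

Do this for the eleven fields $v,w_1,\dots,w_{10}$ in~\eqref{eq:family}. We obtain a family that lies in the open set constructed above and consists of polynomial fields of bounded degree. This proves the Corollary.

\section{Proof of Theorem~\ref{thm:local}}

\subsection{The main proposition}

The \emph{data} for the first block are a real number $s>0$, an integer $n\ge2$, and positive integers $k_1,\dots,k_{n-1}$. To these data we attach several numbers. They will later serve as exponents of small quantities. Put
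$$\alpha_0=s,\qquad A_0=B_0=s-s/\mu,\qquad \beta_0=B_0+q\alpha_0,$$
and for $j=1,\dots,n-1$ put
\begin{equation}\label{eq:aux}
\begin{gathered}
A_j=A_{j-1}+B_{j-1}+(q-1)\alpha_{j-1},\\
u_{j,0}=\beta_{j-1},\qquad u_{j,i}=A_j+\nu u_{j,i-1}\quad(1\le i\le k_j),\\
B_j=B_{j-1}+u_{j,k_j}-\beta_{j-1},
\end{gathered}
\end{equation}
\begin{equation}\label{eq:orders}
\alpha_j=u_{j,k_j},\qquad \beta_j=B_j+q\alpha_j.
\end{equation}
All these numbers are positive and proportional to $s$, and
\begin{equation}\label{eq:ineq}
\alpha_{j-1}<\beta_{j-1}=u_{j,0}<u_{j,1}<\dots<u_{j,k_j}=\alpha_j<\beta_j.
\end{equation}
Put also $\alpha_{-1}=s/(\mu q)$ and $\delta=\alpha_0-\alpha_{-1}>0$. Then for $0\le j\le n-1$
\begin{equation}\label{eq:B}
B_j=\alpha_j-q\alpha_{j-1},\qquad \alpha_j-\alpha_{j-1}\ge\delta.
\end{equation}
Indeed, the equality follows directly from the definitions. The inequality follows by induction, because $\alpha_{j+1}>\beta_j=\alpha_j+q(\alpha_j-\alpha_{j-1})$.

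Finally, put $\rho=\alpha_{n-1}+\delta$ and define increasing piecewise linear functions of $X\in\RR$ by
\begin{equation}\label{eq:H}
\begin{gathered}
H_0=B_0+\nu X,\qquad H_{j+1}=B_j+H_j+(q-1)\min(H_j,\alpha_j)\quad(0\le j\le n-1),\\
T=(q-\nu)\rho+\nu H_n.
\end{gathered}
\end{equation}
For $1\le j\le n-1$ let $X_j$ be the solution of $H_j(X)=\alpha_j$. We call these points \emph{corners}. For $X>s$ we have $H_0>\alpha_0$. Therefore, at a point $X>s$ that is not a corner,
\begin{equation}\label{eq:slope}
T'(X)=\nu^2q^{\,c},\qquad\text{where $c$ is the number of indices $j$ with $X_j>X$.}
\end{equation}
Data for the second block define $\hat T$ and the corners $\hat X_j$ in the same way.

The following proposition says that these broken lines are realized by the flow.

\begin{prop}\label{prop:main}
Fix a generic unfolding of $v\in\HH(M)$ and arbitrary data for both blocks. Then for all small $t>0$ there are a parameter value $\e(t)$ and a point $y(t)\in\Si_\Out$ such that $\e(t)\to0$ as $t\to0$ and the following holds.

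Let $J\subset(\max(s,\hat s),\infty)$ be a segment without corners of either block. For small $t$ and $X\in J$, consider the trajectory of $v_{\e(t)}$ through the point $\xi=t^X\in\Si_\In$.
\begin{enumerate}
\item In forward time it reaches $\Si_\Out$ at a point $y(t)+\Theta(\xi)$, and in backward time at a point $y(t)+\hat\Theta(\xi)$, where $\Theta,\hat\Theta>0$. Neither arc returns to $\Si_\In$ on the way, and both arcs lie in any given neighborhood of $\Gamma$ if $t$ is small enough.
\item As $t\to0$,
$$\frac{\log\Theta(t^X)}{\log t}\to T(X),\qquad \frac{\log\hat\Theta(t^X)}{\log t}\to\hat T(X)\qquad\text{in } C^1(J).$$
\end{enumerate}
\end{prop}

The proposition is proved in Section~\ref{sec:proof}. First we derive the theorem from it.

\subsection{Interlacing the corners}

\begin{lem}\label{lem:zeros}
For every $N$ the data can be chosen so that $W=T-\hat T$ has at least $N$ zeros in $(\max(s,\hat s),\infty)$ which are not corners and at which $W'\ne0$.
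\end{lem}

\begin{proof}
\emph{The order of the corners.} For integers $c,\hat c\ge1$ put $w(c,\hat c)=\nu^2q^c-\hat\nu^2\hat q^{\hat c}$. Start from the pair $(1,1)$ and increase $c$ by unit steps until $w>0$. Then increase $\hat c$ until $w<0$, then increase $c$ again, and so on. Stop when $N+1$ such stages are complete. List the visited pairs in reverse order:
$$(c_0,\hat c_0),\ \dots,\ (c_m,\hat c_m)=(1,1),$$
and write $w_i=w(c_i,\hat c_i)$. Then $w_0\ne0$, and the non-zero terms of the sequence $w_0,\dots,w_m$ change sign at least $N$ times.

Take $n=c_0+1$ and $\hat n=\hat c_0+1$. There are $n-2$ indices $i\in\{1,\dots,m\}$ with $c_i<c_{i-1}$. Assign to them, in order, the corners $X_1,\dots,X_{n-2}$. Assign $\hat X_1,\dots,\hat X_{\hat n-2}$ to the other indices in the same way. Denote by $Y_i$ the corner assigned to $i$. The last corners $X_{n-1}$ and $\hat X_{\hat n-1}$ are not assigned.

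\emph{The distances between the corners.} Put $\hat s=1$, let $s$ vary in $[1,8\nu]$, and put $Y_0=16\nu$. Fix $\Lambda>1$ such that
\begin{equation}\label{eq:Lambda}
(\Lambda-1)|w_i|>\max_l|w_l|\qquad\text{whenever } w_i\ne0.
\end{equation}
The corner $X_j$ depends only on $s$ and $k_1,\dots,k_j$. The function $H_j$ does not depend on $k_j$, while $\alpha_j\to\infty$ as $k_j\to\infty$. Hence $X_j\to\infty$ as $k_j\to\infty$, uniformly in $s$. The same is true in the second block.

We can therefore choose all the integers except $k_{n-1}$ and $\hat k_{\hat n-1}$ one after another, in the order of the indices $i$, so that $Y_i\ge\Lambda Y_{i-1}$ for all $i\le m$ and all $s$. Put $Y_{m+1}=\Lambda Y_m$. If the two remaining integers are large, both last corners exceed $Y_{m+1}$. By~\eqref{eq:slope}, the slope of $W$ on $(Y_i,Y_{i+1})$ is then $w_i$ for $0\le i\le m$.

\emph{The height of the lines.} We now arrange that $W(Y_0)=0$. Since $Y_0<X_{n-1}$, formulas~\eqref{eq:B} and~\eqref{eq:H} give
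$$H_n(Y_0)=\alpha_{n-1}-q\alpha_{n-2}+qH_{n-1}(Y_0).$$
Write $\alpha_{n-1}=s\,\alpha(k)$, where $k=k_{n-1}$, and write $\hat\alpha$ for $\hat\alpha_{\hat n-1}$. Then
$$W(Y_0)=qs\,\alpha(k)-\hat q\hat\alpha+O(1),$$
where $O(1)$ is bounded independently of $s$ and of the two remaining integers. By~\eqref{eq:aux}, $\alpha(k+1)\le2\nu\,\alpha(k)$ for large $k$.

Take $\hat k_{\hat n-1}$ large, and let $k$ be the largest integer with $2q\,\alpha(k)\le\hat q\hat\alpha$. Then $k$ is large too, and $4\nu q\,\alpha(k)>\hat q\hat\alpha$. Hence $W(Y_0)<0$ for $s=1$ and $W(Y_0)>0$ for $s=8\nu$. By continuity we can fix $s$ with $W(Y_0)=0$.

\emph{The zeros.} Now $|W(Y_i)|\le Y_i\max_l|w_l|$ for all $i$, and
$$W(Y_{i+1})=W(Y_i)+w_i(Y_{i+1}-Y_i).$$
By~\eqref{eq:Lambda}, the value $W(Y_{i+1})$ has the sign of $w_i$ if $w_i\ne0$. Otherwise it equals $W(Y_i)$. Since $w_0\ne0$, the numbers $W(Y_1),\dots,W(Y_{m+1})$ are all non-zero, and they change sign at least $N$ times. Each change of sign gives a zero inside an interval on which $W$ is linear with non-zero slope.
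\end{proof}

\subsection{The limit cycles}

Take the data from Lemma~\ref{lem:zeros} and apply Proposition~\ref{prop:main}. Surround the $N$ zeros of $W$ by disjoint segments without corners, contained in $(\max(s,\hat s),\infty)$. On each of these segments
$$\frac{\log\Theta(t^X)-\log\hat\Theta(t^X)}{\log t}\to W(X)$$
in the $C^1$ topology. Hence for small $t$ each segment contains a point $X$ such that $\Theta(\xi)=\hat\Theta(\xi)$ for $\xi=t^X$. The trajectory through $\xi$ is closed. It meets $\Si_\In$ only once, so the $N$ closed trajectories are distinct.

The return map near $\xi$ is $\hat\Theta^{-1}\circ\Theta$. Its multiplier equals
$$\frac{\Theta'(\xi)}{\hat\Theta'(\xi)}=\frac{\xi\Theta'(\xi)/\Theta(\xi)}{\xi\hat\Theta'(\xi)/\hat\Theta(\xi)},$$
and this tends to the ratio of the slopes of $T$ and $\hat T$ on the segment. The ratio differs from 1, so the cycles are hyperbolic for small $t$. Theorem~\ref{thm:local} is thus reduced to Proposition~\ref{prop:main}.

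\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:proof}

\subsubsection*{Idea of the proof}

The return map to $\Si_0$ has two branches, one on each side of the stable separatrix of $P$. Composing them as in the Euclidean algorithm, we get new pairs of branches
$$-x\mapsto a_j-\ell_j(x),\qquad x\mapsto -b_j+r_j(x)\qquad(x>0).$$
The points $a_j$ lie on the separatrix of $P$ that continues $\gamma_1$. We want $a_j\approx t^{\alpha_j}$ and $b_j\approx t^{\beta_j}$ for $j<n$, and we want $a_n=0$, which means that $P$ has a loop.

Each of these numbers except $a_0$ is a difference of two much larger ones, so it cannot be read off from the asymptotics of Dulac maps. We therefore treat the numbers as unknowns and solve each relation for one of its \emph{large} terms. In this form the system can be solved by Brouwer's theorem, for both blocks at once.

\subsubsection*{Orders of magnitude}

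Let $t$ run through a sequence that tends to zero, let $\e\to0$ along it, and allow all numbers and functions to depend on $t$. A positive number $x$ has \emph{order} $X$ if $\log x/\log t\to X$. Thus a larger order means a smaller number. The \emph{elasticity} of a positive function $\varphi$ is $x\varphi'(x)/\varphi(x)$.

We say that $\varphi$ has \emph{type $(B,\lambda)$ on an interval $I$} if the following holds for every $x$ whose order $X$ lies in $I$: the function is eventually defined and smooth near $x$, the value $\varphi(x)$ has order $B+\lambda X$, and the elasticity at $x$ tends to $\lambda$. By Theorem~\ref{thm:dulac}, a Dulac map has type $(0,\lambda(0))$ on $(0,\infty)$.

Our statements will hold for arbitrary sequences. By passing to subsequences one sees that they then hold uniformly when the orders range over compact sets.

\begin{lem}\label{lem:inc}
Let $\varphi$ have type $(B,\lambda)$ on $I$, where $\lambda>0$. Let $a$ have order $\alpha\in I$, and let $h$ have order $H$.
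\begin{enumerate}
\item If $H>\alpha$, then $\varphi(a+h)-\varphi(a)$ and $\varphi(a)-\varphi(a-h)$ have order $B+(\lambda-1)\alpha+H$, and their elasticity in $h$ tends to $1$.
\item If $H<\alpha$ and $H\in I$, then $\varphi(a+h)-\varphi(a)$ has order $B+\lambda H$, and its elasticity in $h$ tends to $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case all points of $[a-h,a+h]$ have order $\alpha$, so the elasticity of $\varphi$ tends to $\lambda$ uniformly on this segment. Since $h/a\to0$, we have $\varphi=(1+o(1))\varphi(a)$ and $\varphi'=(\lambda+o(1))\varphi(a)/a$ there. Both claims follow by integration. In the second case $h/(a+h)\to1$ and $\varphi(a)/\varphi(a+h)\to0$, which gives both claims.
\end{proof}

\subsubsection*{The unknowns and the equations}

We describe the construction for the first block. It is repeated with hats for the second one. Put $z=t^{s/\mu}$ and $e=t^{\nu\rho}$, and set
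$$\sigma_1=z,\qquad\sigma_2=-e,\qquad\sigma_3=-z.$$
Recall that $\sigma_\In=0$. The three splittings $\sigma_0,\hat\sigma_0,\sigma_\Out$ are unknowns. Together with the splittings already fixed, they determine $\e$ and hence all the Dulac maps. The other unknowns are the positive numbers
\begin{equation}\label{eq:list}
b_0,\ a_1,\ b_1,\ \dots,\ a_{n-1},\ b_{n-1}
\end{equation}
and their counterparts in the second block. Put $a_n=0$ and
\begin{align*}
a_0&=\Delta_{10}(z)+\Delta_{30}(z)-b_0,\\
\ell_0(x)&=\Delta_{10}(z)-\Delta_{10}\bigl(z-\Delta_{01}(x)\bigr),\\
r_0(x)&=\Delta_{30}(z)-\Delta_{30}\bigl(z-\Delta_{23}(\Delta_{02}(x)-e)\bigr).
\end{align*}
For $j=1,\dots,n-1$ define
\begin{equation}\label{eq:ell}
\ell_j(x)=r_{j-1}(a_{j-1})-r_{j-1}\bigl(a_{j-1}-\ell_{j-1}(x)\bigr).
\end{equation}
Then start from $b_{j,0}=b_{j-1}$ and $r_{j,0}=r_{j-1}$, and for $i=1,\dots,k_j$ define
\begin{equation}\label{eq:r}
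b_{j,i}=\ell_j(b_{j,i-1})-a_j,\qquad r_{j,i}(x)=\ell_j(b_{j,i-1})-\ell_j\bigl(b_{j,i-1}-r_{j,i-1}(x)\bigr).
\end{equation}
Finally, put $r_j=r_{j,k_j}$. We will check below that these expressions make sense. The equations to be solved are
\begin{align}
b_j&=r_j(a_j)-a_{j+1} && (0\le j\le n-1),\label{eq:E1}\\
a_j&=\ell_j(b_{j,k_j-1})-b_j && (1\le j\le n-1),\label{eq:E2}\\
\sigma_0&=\Delta_{30}(z)-b_0,\label{eq:E3}
\end{align}
their counterparts with hats, and
\begin{equation}\label{eq:E4}
\sigma_\Out=\Delta_\Out(e)-\hat\Delta_\Out(\hat e).
\end{equation}

\subsubsection*{Solving the equations}

Call the numbers $\beta_0,\alpha_1,\beta_1,\dots,\alpha_{n-1},\beta_{n-1}$ defined by the data the \emph{nominal orders} of the unknowns~\eqref{eq:list}. Suppose that the unknowns have orders close to the nominal ones, and that $\sigma_0,\hat\sigma_0,\sigma_\Out\to0$.

For the following computation only, let $\alpha_j,\beta_j$ denote the actual orders, and define $A_j,u_{j,i},B_j$ from them by~\eqref{eq:aux}. We keep $A_0,B_0,\rho$ fixed and do not assume~\eqref{eq:orders}. The inequalities used below are strict at the nominal orders, by~\eqref{eq:ineq} and~\eqref{eq:B}. Hence they hold in a neighborhood of the nominal orders. Put
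$$I_0=(\alpha_{-1},\rho),\qquad I_j=\bigl((\beta_{j-1}-B_{j-1})/q,\ \rho\bigr)\quad(j\ge1).$$
At the nominal orders $I_j=(\alpha_{j-1},\rho)$. So the intervals $I_j$ are nested, and $\alpha_j\in I_j$. We claim that
\begin{equation}\label{eq:types}
\begin{aligned}
&\ell_j\text{ has type }(A_j,\nu)\text{ on }(\alpha_{j-1},\infty)\text{ for }j\ge1,\text{ and on }(\alpha_0,\infty)\text{ for }j=0;\\
&r_j\text{ has type }(B_j,q)\text{ on }I_j.
\end{aligned}
\end{equation}

First let $j=0$. The numbers $\Delta_{10}(z)$ and $\Delta_{30}(z)$ have order $s<\beta_0$, so $a_0$ has order $\alpha_0=s$. Let $x$ have order $X$. If $X>s$, then $\Delta_{01}(x)$ has order $\nu X>s/\mu$, and Lemma~\ref{lem:inc} gives the claim for $\ell_0$. If $X\in I_0$, then $e/\Delta_{02}(x)\to0$ because $X<\rho$. Hence $\Delta_{23}(\Delta_{02}(x)-e)$ has order $qX>s/\mu$, and its elasticity tends to $q$. Lemma~\ref{lem:inc} gives the claim for $r_0$.

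Suppose the claim holds for $j-1$. If $X>\alpha_{j-1}$, then $\ell_{j-1}(x)$ has order $A_{j-1}+\nu X>\alpha_{j-1}$. By Lemma~\ref{lem:inc} applied to~\eqref{eq:ell}, the value $\ell_j(x)$ has order
$$B_{j-1}+(q-1)\alpha_{j-1}+A_{j-1}+\nu X=A_j+\nu X,$$
and the elasticity tends to $\nu$. This proves the claim for $\ell_j$.

It follows by induction on $i$ that $\ell_j(b_{j,i-1})$ has order $u_{j,i}$ for $i\le k_j$, and that $b_{j,i}$ is positive of order $u_{j,i}$ for $i<k_j$. Here we use that $u_{j,i}<\alpha_j$ for $i<k_j$. Now let $X\in I_j$, so that
$$\eta=B_{j-1}+qX-\beta_{j-1}>0.$$
The value $r_{j,0}(x)$ has order $u_{j,0}+\eta$. If $r_{j,i-1}(x)$ has order $u_{j,i-1}+\eta$, then Lemma~\ref{lem:inc} applied to~\eqref{eq:r} shows that $r_{j,i}(x)$ has order
$$A_j+(\nu-1)u_{j,i-1}+u_{j,i-1}+\eta=u_{j,i}+\eta,$$
with the same limit of the elasticity. For $i=k_j$ this order is $B_j+qX$. This proves~\eqref{eq:types}.

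In the right-hand sides of~\eqref{eq:E1} and~\eqref{eq:E2} the subtracted term is negligible, again by~\eqref{eq:ineq}. So these right-hand sides are positive, and their orders are
$$B_j+q\alpha_j\qquad\text{and}\qquad u_{j,k_j},$$
respectively. Each of these orders is an affine function of the orders of those unknowns that \emph{precede} the left-hand side in the list~\eqref{eq:list}.

Taking both blocks together, we obtain an affine map $L$ on the space of orders. Its linear part is nilpotent, and by~\eqref{eq:orders} it fixes the vector of nominal orders. Choose a norm in which $L$ is a contraction. Choose a closed ball $D$ around the nominal vector so small that the computation above is valid on it.

Put $\theta=\min(s,\hat s)/2$. For a fixed $t$, represent each positive unknown $x$ by the coordinate $\log x/\log t$. Let the vector of these coordinates range over $D$, and let $\sigma_0,\hat\sigma_0,\sigma_\Out$ range over $[-t^\theta,t^\theta]$. For small $t$ the right-hand sides of~\eqref{eq:E1}--\eqref{eq:E4} define a continuous map on $D\times[-t^\theta,t^\theta]^3$. As $t\to0$, its first component converges uniformly to $L$. Every term in the other three components has order at least $\min(s,\hat s)>\theta$. Hence for small $t$ the map takes its domain into itself, and by Brouwer's theorem it has a fixed point.

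Choose a fixed point for each small $t$, and let $\e(t)$ be the corresponding parameter value. Clearly $\e(t)\to0$. Every limit point of the first component as $t\to0$ is fixed by $L$, so the unknowns have exactly the nominal orders. From now on $\alpha_j,\beta_j$ again denote these nominal orders, and~\eqref{eq:types} holds with $I_j=(\alpha_{j-1},\rho)$.

\subsubsection*{The dynamical meaning of the solution}

We claim that for $\e=\e(t)$ the following holds whenever the order of $x$ lies in the corresponding interval in~\eqref{eq:types}:
\begin{equation}\label{eq:flow}
\begin{aligned}
&\text{the trajectory of $-x\in\Si_0$ passes through }a_j-\ell_j(x)\in\Si_0;\\
&\text{the trajectory of $x\in\Si_0$ passes through }-b_j+r_j(x)\in\Si_0.
\end{aligned}
\end{equation}
Moreover, these arcs use only transitions between $\Si_0,\dots,\Si_3$.

By~\eqref{eq:E3}, we have $a_0=\sigma_0+\Delta_{10}(z)$ and $-b_0=\sigma_0-\Delta_{30}(z)$. So for $j=0$ the claim is a composition of the transitions~\eqref{eq:trans}.

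Assume the claim for $j-1$. The point $a_{j-1}-\ell_{j-1}(x)$ is positive of order $\alpha_{j-1}$. By~\eqref{eq:ell} and~\eqref{eq:E1}, its trajectory passes through
$$-b_{j-1}+r_{j-1}\bigl(a_{j-1}-\ell_{j-1}(x)\bigr)=a_j-\ell_j(x).$$
This is the first half of~\eqref{eq:flow}. Next, the point $-b_{j,i-1}+r_{j,i-1}(x)$ is negative, and its modulus has order $u_{j,i-1}>\alpha_{j-1}$. By the first half and~\eqref{eq:r}, its trajectory passes through
$$a_j-\ell_j\bigl(b_{j,i-1}-r_{j,i-1}(x)\bigr)=-b_{j,i}+r_{j,i}(x).$$
Finally, $b_{j,k_j}=b_j$ by~\eqref{eq:E2}. This gives the second half.

\subsubsection*{From the entrance to the exit}

Let $\xi\in\Si_\In$ have order $X>s$, where $X$ is not a corner, and write $H_j=H_j(X)$. Then $H_j\ne\alpha_j$ for $0\le j\le n-1$. We also have
\begin{equation}\label{eq:margin}
H_j\ge\alpha_{j-1}+\delta\quad(0\le j\le n-1),\qquad H_n>\rho.
\end{equation}
Indeed, $H_0>\alpha_0=\alpha_{-1}+\delta$. If $H_j\ge\alpha_{j-1}+\delta$, then~\eqref{eq:B} and~\eqref{eq:H} give
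$$H_{j+1}\ge B_j+q\min(H_j,\alpha_j)\ge\alpha_j-q\alpha_{j-1}+q(\alpha_{j-1}+\delta)=\alpha_j+q\delta.$$

By~\eqref{eq:trans}, the trajectory of $\xi$ first meets $\Si_0$ at $a_0+h_0$, where
$$h_0=\Delta_{10}\bigl(z+\Delta_\In(\xi)\bigr)-\Delta_{10}(z).$$
By Lemma~\ref{lem:inc}, $h_0$ has order $H_0$, and its elasticity in $\xi$ tends to $\nu=H_0'$.

Suppose that the trajectory has reached $a_j+h_j$ with $j<n$, where $h_j$ has order $H_j$ and its elasticity in $\xi$ tends to $H_j'$. The order $\min(H_j,\alpha_j)$ of this point lies in $I_j$, by~\eqref{eq:margin}. By~\eqref{eq:flow} and~\eqref{eq:E1}, the trajectory goes on to
$$-b_j+r_j(a_j+h_j)=a_{j+1}+h_{j+1},\qquad h_{j+1}=r_j(a_j+h_j)-r_j(a_j).$$
The two cases of Lemma~\ref{lem:inc} show that $h_{j+1}$ has order $H_{j+1}$, and that its elasticity in $\xi$ tends to $H_{j+1}'$.

Since $a_n=0$, the trajectory finally reaches the point $h_n>0$ of $\Si_0$. It then meets $\Si_2$ at $\Delta_{02}(h_n)-e$. This number is negative because $H_n>\rho$. So the trajectory turns to the exit and meets $\Si_\Out$ at $x_\Out-\Delta_\Out(e)+\Theta(\xi)$, where
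$$\Theta(\xi)=\Delta_\Out(e)-\Delta_\Out\bigl(e-\Delta_{02}(h_n)\bigr).$$
By Lemma~\ref{lem:inc}, $\Theta(\xi)$ has order $(\kappa-1)\nu\rho+\nu H_n=T(X)$, and its elasticity tends to $\nu H_n'=T'(X)$.

The same argument applies to the second block in reversed time. Equation~\eqref{eq:E4} says that
$$x_\Out-\Delta_\Out(e)=\hat x_\Out-\hat\Delta_\Out(\hat e),$$
and we take this point as $y(t)$.

The derivative of $\log\Theta(t^X)/\log t$ with respect to $X$ is the elasticity of $\Theta$. Our limits hold along all sequences, so they are uniform on $J$. This is the required convergence in $C^1(J)$.

Each of the two arcs consists of a number of transitions~\eqref{eq:trans} that does not depend on $t$, and only the first of them involves $\Si_\In$. In each transition the argument of the Dulac map tends to zero with $t$. Hence the arcs do not return to $\Si_\In$ and lie in any given neighborhood of $\Gamma$ for small $t$. This proves Proposition~\ref{prop:main}, and with it Theorems~\ref{thm:open} and~\ref{thm:local}. \qed

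\end{document}
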